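\documentclass{amsart}
\usepackage{amsmath, amssymb}

\newcommand{\lra}{\longrightarrow}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cU}{\mathcal U}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Prep}{Prep}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\title[Semigroups of rational maps of surfaces]{Free subsemigroups, growth, and preperiodic points for rational maps of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

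\begin{document}

\begin{abstract}
We prove a Tits alternative for dominant rational self-maps of an arbitrary surface in characteristic 0: a finitely generated semigroup of such maps either contains a free semigroup on two generators or maps with bounded fibers into a virtually nilpotent group. Its growth is therefore polynomially bounded or exponential. The proof rests on a uniform bound for composita of covers of bounded degree. As an application, we answer a question of Bell and Tucker on isolated preperiodic points for all irreducible quasiprojective surfaces.
\end{abstract}

\maketitle

\section{Introduction}

Bell, Huang, Peng, and Tucker \cite{BHPT} established the following version of the Tits alternative \cite{Tits}.

\begin{thm}
A finitely generated semigroup of rational functions in $\bC(x)$ either has polynomially bounded growth or contains a free semigroup on two generators.
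\end{thm}

They asked whether this persists in higher dimension. Their proof compares canonical heights, a step later sharpened by Beaumont \cite{Beaumont}, and then uses the rigidity of the measure of maximal entropy. On surfaces, the alternative is known for finite morphisms of abelian surfaces \cite{BHPT}, for groups of birational maps by the theorems of Cantat \cite{Cantat} and Rosenblatt \cite{Rosenblatt}, and for polynomial maps of $\bC^2$ that extend to endomorphisms of $\bP^2$ by recent work of Zhang \cite{Zhang}.

A dominant rational self-map of a surface is usually neither invertible nor polarized, and it need not become a morphism on any model. Our main theorem covers all such maps. We say that two elements form a \emph{free pair} if they freely generate a free semigroup.

\begin{thm}\label{main}
Let $X$ be an irreducible surface over an algebraically closed field of characteristic 0, and let $S$ be a finitely generated semigroup of dominant rational maps from $X$ to itself. Then exactly one of the following holds:
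\begin{itemize}
\item[(i)] $S$ contains a free pair; or
\item[(ii)] there is a homomorphism from $S$ to a virtually nilpotent group whose fibers have bounded size.
\end{itemize}
In particular, $S$ contains a free pair or has polynomially bounded growth.
\end{thm}

The homomorphism in (ii) need not be injective, since $f(x,y)=(x^2,y)$ and $g(x,y)=(-x^2,y)$ satisfy $f\circ f=f\circ g$. Dominance cannot be dropped, because there are finitely generated semigroups of $2\times2$ matrices of intermediate growth (see \cite{Ok}).

Bell and Tucker \cite{BT} proposed that the absence of free pairs should also be visible on preperiodic points.

\begin{defn}
Let $f:X\lra X$ be a finite morphism. We write $\Prep(f)$ for its set of preperiodic points, and $\Prep^{**}(f)$ for the set of preperiodic points that lie on no curve along which two different iterates of $f$ agree.
\end{defn}

The following is \cite[Question 4.1]{BT}. We state it for preperiodic rather than periodic points, as the maps $\pm x^2$ show one must.

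\begin{quest}\label{BTQ}
Let $S$ be a finitely generated semigroup of finite morphisms from a quasiprojective variety to itself. If $S$ contains no free pair, is $\Prep^{**}(f)\subseteq\Prep(g)$ for all $f,g\in S$?
\end{quest}

They gave a positive answer for groups of automorphisms of projective varieties. We do so for all finite morphisms of irreducible surfaces.

\begin{thm}\label{prep}
Let $S$ be a finitely generated semigroup of finite morphisms from an irreducible quasiprojective surface in characteristic 0 to itself. If $S$ contains no free pair, then the orbit $Sx$ is finite for every $f\in S$ and every $x\in\Prep^{**}(f)$.
\end{thm}

Our proofs use no heights and no invariant measures. The main geometric ingredient is the following theorem, which involves no dynamics.

\begin{thm}\label{width}
Let $K$ be the function field of a complex surface that is not of general type. For every $D$ there is a $W$ such that, for every subfield $F\supseteq\bC$ of finite index in $K$, the compositum of all extensions of $F$ in $K$ of degree at most $D$ has degree at most $W$ over $F$.
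\end{thm}

For Galois extensions this is a statement about finite groups of birational maps, in the spirit of \cite{PS}. For curves it follows from the Riemann--Hurwitz formula (see \cite{Pakovich} for finer results on fiber products). For non-Galois covers of surfaces it is harder, because the ramification divisor may be contractible even when the branch divisor is big.

The paper is organized as follows. Theorem \ref{width} is proved in Section \ref{covers}. In Section \ref{cancel}, we use it to make a semigroup with no free pair act by automorphisms on an algebraic extension $L$ of a function field. In Section \ref{fields}, we show that the resulting group has a subgroup $H$ of finite index such that finitely generated subgroups of $[H,H]$ act birationally on surfaces. We prove Theorem \ref{main} in Section \ref{nil} and Theorem \ref{prep} in Section \ref{points}. We do not treat positive characteristic or dimension greater than two.

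Throughout, we fix a finitely generated field $k\subset\bC$ over which $X$ and the generators of $S$ are defined, and put $K=k(X)$. All fields contain $k$ and all embeddings are over $k$. The dominant self-maps of a surface of general type form a finite group, so we assume that $X$ is not of general type. We use standard facts about surfaces and pairs from \cite{BHPV,KM} freely.

\section{Covers of bounded degree}\label{covers}

We first record what we need from the equivariant minimal model program and the classification of surfaces.

\begin{lem}\label{class}
Let $Y$ be a smooth projective surface over a subfield of $\bC$, not of general type. Let $\Gamma$ be a group of automorphisms of $Y$ acting on the N\'eron--Severi group through a finite group. After an equivariant birational map, one of the following holds:
\begin{itemize}
\item[(a)] $Y$ is a del Pezzo, K3, or Enriques surface, or a torsor under an abelian surface; or
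\item[(b)] $Y$ has an equivariant fibration onto a curve, which has fibers of genus 0, or is the Albanese fibration of a bielliptic surface, or is the Iitaka fibration of a surface of Kodaira dimension 1.
\end{itemize}
\end{lem}

The automorphism group of a surface in (a), or of a curve of genus at most 1, has a faithful linear representation of bounded dimension, once we divide by translations in the case of a torsor under an abelian variety. For del Pezzo surfaces and conics it comes from anticanonical sections. In the other cases it comes from integral cohomology (of the K3 cover, for an Enriques surface).

\begin{prop}\label{finite}
There is a $C_0$ with the following property. If a subfield $E\subseteq K$ has transcendence degree 1 over $k$ or contains a copy of $K$, then every finite subgroup of $\Aut(E/k)$ has order at most $C_0$.
\end{prop}

\begin{proof}
Over a fixed finitely generated field of characteristic 0, the finite subgroups of $\GL_n$ have bounded order \cite{Serre}. So do the rational torsion subgroups of all isogeny factors of a fixed abelian variety, as one sees by reducing at two primes.

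If $E$ is the function field of a curve, its Jacobian is an isogeny factor of the Albanese variety of $X$. Its genus is therefore bounded, and the two facts above together with the Hurwitz bound give the result.

If $E$ contains a copy of $K$, it has the same Kodaira dimension and irregularity as $X$. We apply Lemma \ref{class} over $k$. Case (a) follows from the same two facts. In case (b), the group induced on the base is bounded by the case of curves, and the kernel acts faithfully on the generic fiber. If this fiber has genus 0, the kernel embeds in $\GL_3(K)$. Otherwise the Albanese or Iitaka fibration of $X$ maps onto the given fibration. The Jacobian of the generic fiber then becomes isogenous to a fixed elliptic curve over a fixed finitely generated field, and the kernel is again bounded.
\end{proof}

For the rest of this section we work over $\bC$, with $K$ as in Theorem \ref{width} and $F$ of finite index in $K$. We write $\tilde E$ for the Galois closure of an extension $E/F$.

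\begin{lem}\label{special}
For every $D$ there is a $W_0$ such that $[E:F]\le W_0$ whenever $E\subseteq K$ is a compositum of extensions of $F$ of degree at most $D$ and $\tilde E$ is not of general type.
\end{lem}

\begin{proof}
The Galois group $\Gamma$ of $\tilde E/F$ has exponent dividing $D!$. Finite linear groups of bounded dimension and exponent have bounded order, and so do such groups of translations. Thus $|\Gamma|$ is bounded in case (a) of Lemma \ref{class}. In case (b), the kernel $\Gamma_0$ of the action on the base curve $\tilde C$ has bounded order.

Write the subgroup fixing $E$ as $U=\bigcap_iU_i$ with $[\Gamma:U_i]\le D$, and put $U_I=\bigcap_{i\in I}U_i$. Then
\[ U\Gamma_0=\bigcap_{|I|\le|\Gamma_0|}U_I\Gamma_0. \]
Indeed, if $g\notin U\Gamma_0$, we may choose for each $\gamma\in\Gamma_0$ an index $i$ with $g\gamma\notin U_i$. Hence $\tilde C/U\lra\tilde C/\Gamma$ is a compositum of covers of degree at most $D'=D^{|\Gamma_0|}$.

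Let $n$ be its degree. Both curves have genus at most the irregularity $q$ of $K$, and each branch point contributes at least $n/D'$ to the ramification divisor. By Riemann--Hurwitz there are at most $D'(2q+2)$ branch points. Their complement has boundedly many \'etale covers of degree at most $D'$, so $n$ is bounded. Finally, $[E:F]\le n|\Gamma_0|$.
\end{proof}

We turn to Galois closures of general type. Let a finite group $\Gamma$ act faithfully on a minimal surface $Y_0$ of general type. We call a divisorial valuation \emph{essential} if $e>1+a$, where $e$ is the order of its inertia group and $a\ge0$ is its discrepancy over $Y_0$.

\begin{lem}\label{fixed}
There is a smooth model over $Y_0$ on which all essential valuations are curves, and these curves $C$ satisfy $\sum\max(0,-C^2)=O(K_{Y_0}^2)$. The implied constant depends only on $|\Gamma|$.
\end{lem}

\begin{proof}
Put $v=K_{Y_0}^2$. By Noether's inequality and formula, the Betti numbers of $Y_0$ are $O(v)$. Let $1\ne g\in\Gamma$. Since $|5K_{Y_0}|$ is birational, it contains two eigensections of $g$ with different eigenvalues, and one of them vanishes along any curve fixed pointwise by $g$. So these curves, which are smooth and disjoint, satisfy $\sum K_{Y_0}\cdot C\le10v$. At most $b_2$ of them have $K_{Y_0}\cdot C=0$. Adjunction and the Hodge index theorem give
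\[ -2-K_{Y_0}\cdot C\le C^2\le10K_{Y_0}\cdot C, \]
so their number, their total genus, and $\sum|C^2|$ are $O(v)$. By the Lefschetz formula, $g$ has $O(v)$ isolated fixed points.

Now take an essential valuation centered at a point, and let $g$ generate its inertia group. Linearize $g$ at this point. The valuation has negative discrepancy for the quotient of $\bC^2$ by $g$ with its branch divisor. This pair is klt, so it has finitely many such valuations centered at the origin, and it has none if $g$ is a reflection. There are finitely many linear types. Hence there are $O(v)$ essential valuations centered at points.

Each of them is extracted by at most $a<|\Gamma|$ blow-ups. Each blow-up creates a $(-1)$-curve and lowers by 1 the self-intersections of at most $|\Gamma|+2$ fixed or exceptional curves. The lemma follows.
\end{proof}

Below, we identify a divisor class with its pullbacks and divide intersection numbers by the degree over $F$. A bar denotes the average of the Galois conjugates over $F$. Extensions of $F$ are \emph{independent} if the degree of their compositum is the product of their degrees.

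\begin{lem}\label{block}
For every $D$ there are $m,c,c'>0$ with the following property. Let $E$ be the compositum of independent extensions $E_1,\dots,E_m$ of $F$ of degree at most $D$, with each $\tilde E_i$ of general type. Then there are a nef and big class $P$ on a model of $F$ and a class $\kappa$ on a model $Y_E$ of $E$ such that:
\begin{itemize}
\item[(i)] $K_Z-\kappa$ is effective on every smooth projective surface $Z$ mapping onto $Y_E$;
\item[(ii)] $\bar\kappa-cP$ is pseudoeffective; and
\item[(iii)] $-(\kappa-\bar\kappa)^2\le c'P^2$.
\end{itemize}
\end{lem}

\begin{proof}
The quotient of the canonical model of $\tilde E$ by the Galois group is a klt pair. Let $P$ be its log canonical class. For a divisorial valuation $\omega$ of $F$, put
\[ \theta(\omega)=\max\Big(0,\;1-\frac{1+a}{\tilde e}\Big), \]
where $\tilde e$ is the ramification index in $\tilde E$ of a valuation above $\omega$, and $a$ is its discrepancy over the minimal model. When positive, $\theta(\omega)$ is minus the discrepancy of $\omega$ for the pair. It is also the maximum of $1/n$ times the order of the pole at $\omega$, over all $n$ and all $n$-canonical forms of $F$ that become regular on $\tilde E$. Define $\theta_i$ in the same way from $\tilde E_i$. The description by forms shows that $\theta_i\le\theta$.

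Let $Y$ be obtained from the pair by extracting exactly the exceptional valuations with $\theta>0$. Put $\Theta=\sum\theta(\omega)\omega$ and $\Theta_i=\sum\theta_i(\omega)\omega$. Then $K_Y+\Theta=P$, and valuations exceptional over $Y$ have nonnegative discrepancy for $(Y,\Theta)$. Each $(Y,\Theta_i)$ is klt with coefficients in $\frac1{D!}\bZ$, and $K_Y+\Theta_i$ is big. By \cite[Lemma 7.3]{HMX}, there is then a $\beta\in(0,1)$, depending only on $D$, such that
\begin{equation}\label{acc}
K_Y+(1-\beta)\Theta_i\ \text{ is big.}
\end{equation}

Let $Y_E$ be the normalization of $Y$ in $E$. Let $R$ be the divisor on $Y_E$ with coefficient $\min(e-1,e\theta(\omega))$ at a curve of ramification index $e$ above $\omega$. Put
\[ \kappa=K_Y+R=P-N,\qquad N=\Theta-R\ge0. \]
A curve of $Z$ that maps onto a curve of $Y$ has nonnegative coefficient in $K_Z-\kappa$ by Riemann--Hurwitz. Any other curve already has nonnegative coefficient in $K_Z-P$. This proves (i).

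Fix $\omega$ with $\theta(\omega)>0$. By independence, the set of $F$-embeddings of $E$ is the product of the corresponding sets for the $E_i$. A generator of an inertia group above $\omega$ permutes this product. Let $e$ be the length of the cycle through a uniformly random point. The coefficient $r$ of $\omega$ in $\bar R$ is the expected value of $\min(1-1/e,\theta(\omega))$. The action on some factor is nontrivial, so $r\ge\theta(\omega)/2D$.

Let $e_i$ be the order of the action on the $i$-th factor, so that $\theta_i(\omega)\le1-1/e_i$. If at least $m_0$ indices share the value $e_i$, then $e_i$ divides $e$ with probability at least $1-\delta$, where $\delta=D(1-1/D)^{m_0}$. In that case $r\ge(1-\delta)\theta_i(\omega)$. There are at most $D!\,m_0$ other indices, and each has $\theta_i(\omega)\le2Dr$. Taking first $m_0$ and then $m$ large in terms of $D$, we obtain
\[ \frac{1-\beta}{m}\sum_i\Theta_i\le\Big(1-\frac\beta2\Big)\bar R. \]
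By \eqref{acc}, the class $\bar\kappa-\frac\beta2\bar R$ is big, and hence so is $\bar\kappa-\frac\beta{4D}\Theta$. Since $\bar\kappa-K_Y$ is effective, (ii) holds with $c=(1+4D/\beta)^{-1}$.

For (iii), we have $-(\kappa-\bar\kappa)^2=\bar N^2-N^2$. By (ii), $0\le\bar N\cdot P\le P^2$, so $\bar N^2\le P^2$ by the Hodge index theorem. On the normalization $\tilde Y$ of $Y$ in $\tilde E$, the divisor $N$ is effective, has bounded coefficients, and is supported on essential curves. Every curve of $\tilde Y$ appears on the model of Lemma \ref{fixed}, so that model maps to $\tilde Y$. Contractions do not lower self-intersections, and distinct curves meet nonnegatively. Thus $-N^2\le O(P^2)$, with a constant depending only on $[\tilde E:F]\le D!^m$.
\end{proof}

\begin{prop}\label{gt}
For every $D$ there is an $n$ such that any compositum of $n$ independent extensions of $F$ of degree at most $D$, each with Galois closure of general type, is of general type.
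\end{prop}

\begin{proof}
Group the extensions into $l$ blocks of size $m$. Let $P_j$ and $\kappa_j$ be the classes given by Lemma \ref{block}, and put $x_j=\kappa_j-\bar\kappa_j$. Suppose that the compositum is not of general type. On a smooth model $Z$ mapping to the models of all the blocks, there is then a nonzero nef class $A$ with $K_Z\cdot A\le0$.

We compute on an equivariant smooth model of the Galois closure that maps to $Z$. The classes of average zero form a negative definite space, which contains $A-\bar A$ and the $x_j$. By independence, the average of $x_j$ over the subgroup fixing another block is zero, so the $x_j$ are pairwise orthogonal. Parts (i) and (ii) of Lemma \ref{block} give
\[ x_j\cdot(A-\bar A)=\kappa_j\cdot A-\bar\kappa_j\cdot\bar A\le-c\,P_j\cdot\bar A<0. \]
Now Bessel's inequality, part (iii), and the Hodge index theorem give
\[ \bar A^2\ge-(A-\bar A)^2\ge\sum_{j=1}^l\frac{c^2(P_j\cdot\bar A)^2}{c'P_j^2}\ge\frac{lc^2}{c'}\bar A^2. \]
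The sum is positive, so $\bar A^2>0$ and $l\le c'/c^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{width}]
An extension of degree at most $D$ is reached by fewer than $D$ minimal extensions. It therefore suffices to bound, uniformly in $F$, the number of minimal extensions of $F$ in $K$ of degree at most $D$.

If there are sufficiently many, we can choose a long sequence $E_1,E_2,\dots$ of them in which no term lies in the Galois closure of the compositum of its predecessors, since that closure has boundedly many subfields containing $F$. By minimality, each term meets this closure in $F$, so the sequence is independent. Group it into blocks of a fixed size greater than $\log_2W_0$. By Lemma \ref{special}, the compositum of each block has Galois closure of general type. Since $K$ is not of general type, Proposition \ref{gt} bounds the number of blocks.
\end{proof}

Base change from $k$ to $\bC$ preserves degrees and composita, so Theorem \ref{width} also holds for $K=k(X)$.

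\section{Cancellation}\label{cancel}

From now on, $S$ contains no free pair. We identify maps with their pullbacks, so that $S$ is a semigroup of embeddings $K\lra K$. This only reverses the order of composition. Embeddings can be cancelled on the left, so a relation between $a,b\in S$ gives
\begin{equation}\label{ore}
aS\cap bS\ne\emptyset.
\end{equation}
We call a subfield of $K$ \emph{large} if it contains $uK$ for some $u\in S$. By \eqref{ore}, large subfields are closed under finite intersections and under images and preimages by elements of $S$.

\begin{prop}\label{embed}
There are an element $\tau\in S$, a subfield $L$ of an algebraic closure of $K$, and a homomorphism $\rho:S\lra\Aut(L/k)$ such that:
\begin{itemize}
\item[(i)] $L$ is the union of a chain of fields that begins with $\tau K$, has bounded successive degrees, and consists of fields that embed in $K$; and
\item[(ii)] $\rho(s)$ agrees with $s$ on $\tau K$ for every $s\in S$.
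\end{itemize}
In particular, the fibers of $\rho$ have at most $[K:\tau K]$ elements.
\end{prop}

If $S$ consists of automorphisms, we take $L=K$, so assume that it does not. Let $D$ bound the degrees of the generators of $S$. For $F$ of finite index in $K$, let $\Delta_KF$ be the compositum of all extensions of $F$ in $K$ of degree at most $D$. This operation preserves inclusions.

By Theorem \ref{width}, we may choose $t\in S$ so that $[\Delta_K(tK):tK]$ is maximal. Then $tK\ne K$. For $s\in S\cup\{1\}$ we have $s\Delta_K(tK)\subseteq\Delta_K(stK)$, and maximality forces equality. In particular $\Delta_K(stK)\subseteq sK$, so
\begin{equation}\label{equiv}
\Delta_K(sF)=s\Delta_KF\quad\text{whenever }F\subseteq tK.
\end{equation}

Let $K_\infty=\bigcup_nt^{-n}K$ be the direct limit of $K$ under $t$. We write $\Delta$ for the same operation performed in $K_\infty$. By \eqref{equiv}, we have $\Delta(t^{-n}K)\subseteq t^{-n-1}K$. Let $E$ be large. Since $K/uK$ is a tower of extensions of degree at most $D$, we have $K_\infty=\bigcup_i\Delta^iE$. Moreover, if $s\in S\cup\{1\}$, then $\phi=st^n$ is defined on $t^{-n}K$, and \eqref{equiv} gives by induction
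\begin{equation}\label{chart}
\phi(\Delta^iE)=\Delta_K^i\,\phi(E)\qquad(i\le n).
\end{equation}

An isomorphism $\Delta^iE\lra\Delta^iE'$ taking $E$ onto $E'$ also takes $\Delta^jE$ onto $\Delta^jE'$ for $j\le i$. Hence $\Aut(K_\infty/E)$ is the inverse limit of the groups $\Aut(\Delta^iE/E)$, and it has order at most $C_0$ by Proposition \ref{finite}. The directed union
\[ \Sigma=\bigcup_{E\text{ large}}\Aut(K_\infty/E) \]
is therefore a finite group. It is normalized by $t$. We put $L=K_\infty^\Sigma$ and $K'=K\cap L$. Then $K'$ is large and $tK'\subseteq K'$.

\begin{lem}\label{rigid}
For every large $E$ there is an $n(E)$ with the following property. If $n\ge n(E)$, $s,s'\in S\cup\{1\}$, and $st^n$ and $s't^n$ agree on $E$, then they agree on $K'$.
\end{lem}

\begin{proof}
The groups in the inverse system above are finite. So there is an $i$ such that $K\subseteq\Delta^iE$ and every element of $\Aut(\Delta^iE/E)$ agrees on $K$ with an element of $\Sigma$. Take $n(E)=i$. By \eqref{chart}, the maps $st^n$ and $s't^n$ have the same image on $\Delta^iE$. They therefore differ by an element of $\Aut(\Delta^iE/E)$, which fixes $K'$.
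\end{proof}

\begin{proof}[Proof of Proposition \ref{embed}]
Put $F_0=t^jK'$, where $j=n(tK')$, and write $s\approx s'$ if $s$ and $s'$ agree on $F_0$. Fix $g\in S$ and $n\ge\max(1,n(gF_0))$. Lemma \ref{rigid} gives two cancellation rules:
\[ st\approx s't\ \Longrightarrow\ s\approx s',\qquad\qquad st^ng\approx s't^ng\ \Longrightarrow\ st^n\approx s't^n. \]

The elements $a=gt^n$ and $b=gt^{2n}$ satisfy a nontrivial relation. Both have degree greater than 1, so neither side is a suffix of the other, and the relation has the form $paq=p'bq$ for possibly empty words $p,p',q$. Multiply it on the left by $t^n$. Every letter $g$ is now preceded by $t^n$, so our rules allow us to cancel $q$ and then $t^n$. We obtain
\[ st^ng\approx s't^n \]
for some $s,s'\in S\cup\{1\}$. By \eqref{chart}, the map $(st^n)^{-1}(s't^n)$ is an isomorphism $\Delta^nF_0\lra\Delta^n(gF_0)$ that extends $g|_{F_0}$. For each $n$ there are only finitely many such isomorphisms. Letting $n$ grow and choosing a compatible sequence, we find an automorphism $\tilde g$ of $K_\infty$ that agrees with $g$ on $F_0$.

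We have $\Sigma=\Aut(K_\infty/F_0)$. The group $\tilde g\Sigma\tilde g^{-1}$ fixes the large field $gF_0$, so it equals $\Sigma$. Thus $\tilde g$ restricts to an automorphism $\rho(g)$ of $L$. For $g,h\in S$, the maps $\tilde g\tilde h$ and $\widetilde{gh}$ agree on the large field $F_0\cap h^{-1}F_0$, so they differ by an element of $\Sigma$. Hence $\rho$ is a homomorphism. Choose $\tau$ with $\tau K\subseteq F_0$. Then (ii) holds, and (i) holds for the chain consisting of $\tau K$ and the fields $(\Delta^iF_0)^\Sigma$.
\end{proof}

\section{Invariant function fields}\label{fields}

The group generated by a semigroup with no free pair may itself contain free pairs \cite{IS}. We must therefore keep track of the semigroup.

\begin{defn}
A group $G$ has property $(*)$ if it is finitely generated and is generated as a group by a subsemigroup $T$ with no free pair.
\end{defn}

Such a $T$ satisfies \eqref{ore} on both sides, so $G=T^{-1}T=TT^{-1}$. It follows that for every finite $\Phi\subset G$ there is a $u\in T$ with $u\Phi\subset T$. The same is true of all positive powers of $u$. Thus $(*)$ passes to subgroups of finite index, as well as to quotients, and $T$ may be taken to be finitely generated.

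\begin{prop}\label{flat}
The group generated by $\rho(S)$ has a subgroup $H$ of finite index with the following property. If $M\subseteq[H,H]$ is finitely generated, then every finitely generated subfield of $L$ lies in an $M$-stable finitely generated subfield.
\end{prop}

This resembles the flatness theorem of Shalom and Willis \cite{SW}, but we do not yet know that our group is nilpotent. We will deduce it from a combinatorial statement.

\begin{defn}
A \emph{flow} on a group $G$ is a nonempty set $\cX$ of functions $z:G\lra\bZ$ with $z(1)=0$ that is compact for pointwise convergence and stable under the right action $(zx)(y)=z(xy)-z(x)$, and that satisfies the following condition for some constants $C_j$.
\begin{itemize}
\item[(F)] Let $\Phi\subset G$ be finite, let $\beta:\Phi\lra\bZ$, and let $j\ge1$. There are at most $C_j$ functions on $\Phi$ of the form $\max(z-\alpha,\beta-j)$, where $z\in\cX$, $\alpha\in\bZ$, and $z-\alpha\le\beta$ on $\Phi$.
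\end{itemize}
We put $\ell(y)=\max_{z\in\cX}z(y)$, which is subadditive. The \emph{rate} of a finite set $\Phi\ni1$ is $\lim_n\frac1n\max_{\Phi^n}\ell$. A \emph{system} of size $r$ consists of $z_i\in\cX$, $y_i\in G$, and $\alpha_i\in\bZ$ for $1\le i\le r$ such that
\[ z_j(y_j)-\alpha_j>z_i(y_j)-\alpha_i\qquad(i\ne j). \]
The \emph{rank} of $\cX$ is the largest size of a system.
\end{defn}

Taking $\beta(y_j)=z_j(y_j)-\alpha_j$ shows that the rank is at most $C_1$. It is a version of the tropical rank of \cite{DSS}. One may think of $z(y)$ as $\log\|vy\|$ for a unit vector $v$ in a representation over a nonarchimedean local field. The next lemma then constructs a quotient representation.

\begin{lem}\label{quot}
Let $\cY\subseteq\cX$ be flows on a finitely generated group. Then there is a set $\cX'$, either empty or a flow of smaller rank than $\cX$, such that every $\Phi$ with positive rate on $\cX$ has positive rate on $\cY$ or on $\cX'$.
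\end{lem}

\begin{proof}
Let $\ell_0$ be the function $\ell$ of $\cY$. For a positive integer $R$ and $z\in\cX$, put
\[ \psi_R=\max(\ell,\ell_0+R),\qquad z_R(x)=\max_y\big(z(xy)-\psi_R(y)\big). \]
Then $z-R\le z_R\le z$, $z_R(xh)\le z_R(x)+\ell(h)$, and $(zh)_R(x)=z_R(hx)-z(h)$. Fix a nonprincipal ultrafilter on the values of $R$. Let $\cX'$ be the closure of the set of limits of $z_R-z_R(1)$, where $z$ varies with $R$ in such a way that $z_R(1)+R\to\infty$. This set is compact and stable. On a finite set, finitely many elements of $\cX'$ agree with such functions $z_R-z_R(1)$ for a common large $R$.

To check (F), take finitely many functions $z_R-\alpha\le\beta$ on $\Phi$. Let $\Psi$ be a finite set on which all the maxima defining them are attained. Define $\beta'$ on $\Phi\Psi$ by
\[ \beta'(v)=\min\{\beta(x)+\psi_R(y)\mid x\in\Phi,\ y\in\Psi,\ xy=v\}. \]
Then $z-\alpha\le\beta'$, and $\max(z-\alpha,\beta'-j)$ determines $\max(z_R-\alpha,\beta-j)$. So (F) holds.

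Now let $(z_i',x_i,\alpha_i)$ be a system in $\cX'$, with $z_i'$ coming from $z_i\in\cX$. Let $y_i$ attain the maximum defining $z_{i,R}(x_i)$. Then $(z_i,x_iy_i,\alpha_i+z_{i,R}(1))$ is a system in $\cX$. For any $z_0\in\cY$ and any $C$ we have
\[ z_0(x_jy_j)-\psi_R(y_j)-(C-R)\le\ell(x_j)-C. \]
Since $z_{i,R}(1)+R\to\infty$, we may adjoin $(z_0,1,C-R)$ to the system if we take first $C$ and then $R$ large. Thus $\cX'$ has smaller rank.

Finally, let $\Phi$ have rate $\lambda>0$ on $\cX$ and rate 0 on $\cY$. Put $n=\lceil R/\lambda\rceil$, and choose a word $w\in\Phi^{2n}$ and a $z$ with $z(w)\ge2n\lambda$. For $i\le n$ write $w=p_iy_i$, with $p_i$ of length $i$. Then $\psi_R(y_i)\le(2n-i)\lambda+o(n)$, so
\[ i\lambda-o(n)\le z_R(p_i)\le z(p_i)\le i\lambda+o(n). \]
For fixed $q$ and large $R$, there is therefore an $i\le n-q$ with $z_R(p_{i+q})-z_R(p_i)\ge q\lambda/2$. Also $(zp_i)_R(1)=o(R)$. The functions $zp_i$ thus give an element of $\cX'$ whose maximum on $\Phi^q$ is at least $q\lambda/2$.
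\end{proof}

The irreducible case adapts the familiar use of limit maps of minimal rank in the theory of linear groups.

\begin{lem}\label{irred}
Let $\cX$ be a flow of rank $r$ on a group $G$ with property $(*)$. Suppose that, for every subgroup $H$ of finite index, every flow on $H$ contained in the restriction $\cX|_H$ has rank $r$. Then $\cX$ is finite.
\end{lem}

\begin{proof}
Put $f_y(z)=z(y)-\ell(y)\le0$. We first claim that for every $H$ of finite index there are a finite $\Phi_H\subset H$ and a constant $c_H$ with
\begin{equation}\label{unif}
\max_{h\in\Phi_H}f_y(zh)\ge-c_H\qquad(z\in\cX,\ y\in G).
\end{equation}
Indeed, for each $z$ the hypothesis gives a system $(zh_i,y_i,\alpha_i)$ of size $r$ with $h_i\in H$. The same $h_i,y_i,\alpha_i$ work in a neighborhood of $z$, so finitely many choices suffice. Fix $\alpha$ large relative to these choices. If all the $f_y(zh_i)$ were sufficiently negative, we could adjoin $(z',y,\alpha)$, where $z'(y)=\ell(y)$. This is impossible, and the claim follows.

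By (F) with $\beta=\ell$, for each $j$ there is a partition of $\cX$ into at most $C_j$ sets on which all the functions $\max(f_y,-j)$ are constant. So $\cX$ is finite if the $f_y$ are uniformly bounded. We suppose that they are not and derive a contradiction.

Call a sequence $(p_n)$ \emph{admissible}, with limit $f:\cX\lra[-\infty,0]$, if:
\begin{itemize}
\item for each $h\in G$ we have $p_nh\in T$ for large $n$;
\item for each $j$ we have $\max(f_{p_n},-j)=\max(f,-j)$ for large $n$; and
\item $\inf f=-\infty$.
\end{itemize}
By the partitions above, the second condition can always be achieved by passing to a subsequence. Admissible sequences exist. Indeed, $-\min f_y=\ell(y)+\ell(y^{-1})$ is symmetric, subadditive, and unbounded. If it is large at $y$, then it is large at $u$ or at $uy$, and for any finite $\Phi$ we may choose $u$ with $u\Phi\cup uy\Phi\subset T$.

Write $f'\preceq f$ if $f'\le f+C$ for some constant $C$. There is no strictly decreasing chain $f_1\succ\dots\succ f_{r+1}$ of limits. For given such a chain, we could choose $\beta_i\in\bZ$ and $z_i\in\cX$, in decreasing order of $i$, so that
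\[ f_i(z_i)-\beta_i>f_j(z_i)-\beta_j\qquad(j\ne i). \]
At step $i$, we first take $\beta_i$ large enough for the points already chosen, and then take $z_i$ with $f_i(z_i)$ finite and $f_i(z_i)-f_{i+1}(z_i)$ large. Late terms of the sequences would then give a system of size $r+1$. We may therefore fix an admissible sequence $(p_n)$ whose limit $f$ is minimal.

Passing to a subsequence, we may assume for each $h\in G$ that $\ell(p_nhp_n)-2\ell(p_n)$ is either bounded or tends to $-\infty$. Let $H$ be the set of $h$ for which it is bounded. Choose $z_n$ with $z_n(p_n)=\ell(p_n)$. For $x\in G$, applying \eqref{unif} for $G$ with $z=z_np_nx$ and $y=p_n$ shows that $x\Phi_G$ meets $H$. In particular there is some $h_0\in H$, and replacing $p_n$ by $p_nh_0$ allows us to assume that $1\in H$. We have
\begin{equation}\label{synd}
G=H\Phi_G^{-1}.
\end{equation}

For $h\in H$,
\[ f_{p_nhp_n}(z)=f_{p_n}(z)+f_{p_n}(zp_nh)+O(1). \]
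After passing to a diagonal subsequence, each $(p_nhp_n)$ is thus admissible, with a limit $f'\preceq f$. Minimality gives $f\preceq f'$. Hence there is a constant $b_h$ such that, for each $R$ and all large $n$,
\[ f_{p_n}(z)\ge-R\quad\Longrightarrow\quad f_{p_n}(zp_nh)\ge-b_h. \]
Let $\Psi\subset H$ be a finite set containing 1, let $R\ge\max_\Psi b_h$, and let $n$ be large. The semigroup $\Gamma\subseteq T$ generated by $p_n\Psi$ maps $\cU=\{f_{p_n}\ge-R\}$ into itself, so $\Gamma^{-1}$ maps $\cX\setminus\cU$ into itself. Both sets are nonempty and compact.

Since $\Gamma$ has no free pair, $\Gamma w\cap\Gamma w'\ne\emptyset$ for all $w,w'\in\Gamma$. So the sets $\cU w$ are directed downward, and for each $a\in\Gamma$ the sets $\cU wa$ are cofinal among them. Their intersection is therefore nonempty and stable under the \emph{group} generated by $\Gamma$, which contains $p_n$ and $\Psi$. The same argument for $\Gamma^{-1}$ gives such a stable set in $\cX\setminus\cU$.

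Evaluating at a point of the stable set in $\cU$ gives
\[ \ell(p_nhp_n)\ge2\ell(p_n)-2R-\ell(h^{-1}) \]
for every $h$ in the group generated by $\Psi$. Thus $H$ is a subgroup. By \eqref{synd} it has finite index, so we may take $\Psi$ to generate it and $R\ge c_H$. The stable set in $\cX\setminus\cU$ now contradicts \eqref{unif}.
\end{proof}

\begin{prop}\label{rate}
Let $\cX$ be a flow on a group $G$ with property $(*)$. Then $G$ has a subgroup $H$ of finite index such that every finite subset of $[H,H]$ containing 1 has rate 0.
\end{prop}

\begin{proof}
We use induction on the rank. If Lemma \ref{irred} applies, then a subgroup $H$ of finite index fixes every $z\in\cX$. Each $z$ is a homomorphism on $H$ and so vanishes on $[H,H]$. Otherwise, after passing to a subgroup of finite index, we have a flow $\cY\subseteq\cX$ of rank smaller than the original rank. We apply the inductive hypothesis to $\cY$ and to the flow $\cX'$ of Lemma \ref{quot}, and intersect the two subgroups.
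\end{proof}

\begin{proof}[Proof of Proposition \ref{flat}]
Let $G$ be the group generated by $\rho(S)$. We may assume that $L$ is not finitely generated. We now let $\Delta F$ denote the compositum of all extensions of $F$ in $L$ of degree at most $D$, for a new $D$. This operation commutes with $G$, and $[\Delta F:F]\le W$ by Theorem \ref{width}. Put $K_a=\Delta^a(\tau K)$. For $D$ large enough, these fields increase strictly and exhaust $L$.

Let $\ell(g)$ be the least integer $n$ such that $gK_a\subseteq K_{a+n}$ for some $a$. The inclusion then holds for all larger $a$, so $\ell$ is finite and subadditive. Let $\cX$ be the closure of the set of functions $y\mapsto\ell(xy)-\ell(x)$ with $x\in G$. It is compact and stable, and its pointwise maximum is $\ell$.

To check (F), take finitely many functions $\ell(x\,\cdot)-\alpha\le\beta$ on $\Phi$. For large $a$ and $0\le i\le j$, we have
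\[ \ell(xy)-\alpha\le\beta(y)-i\quad\Longleftrightarrow\quad yK_{a+i-\beta(y)}\subseteq x^{-1}K_{a+\alpha}. \]
Let $B_i$ be the compositum of the fields $yK_{a+i-\beta(y)}$ for $y\in\Phi$. The truncated function is determined by $B_j\cap x^{-1}K_{a+\alpha}$, which lies between $B_0$ and $B_j$. Since $B_j\subseteq\Delta^jB_0$, there are at most $2^{W^j}$ such fields. So $\cX$ is a flow.

Take $H$ from Proposition \ref{rate}, and let $\Phi\ni1$ be a finite symmetric generating set for $M$. For some $n$, the number $m=\max_{\Phi^n}\ell$ satisfies $W^m<2^n$. Let $a$ be large, and let $F_i$ be the compositum of the fields $gK_a$ with $g\in\Phi^i$. Then
\[ K_a=F_0\subseteq F_1\subseteq\dots\subseteq F_n\subseteq K_{a+m}. \]
Comparing degrees gives $F_i=F_{i+1}$ for some $i$, and this field is $M$-stable.
\end{proof}

\section{Solvable and nilpotent groups}\label{nil}

Okni\'nski and Salwa \cite{OS} proved that a finitely generated semigroup of invertible matrices with no free pair generates a virtually nilpotent group. So \emph{linear groups with property $(*)$ are virtually nilpotent}. We need two more consequences of $(*)$. The first is an argument of Milnor \cite{Milnor}, and the second uses Schottky sets as in \cite{Gouezel}.

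\begin{lem}\label{milnor}
Let $G$ have property $(*)$ and let $N$ be normal in $G$. Then any $h_1,\dots,h_m\in N$ lie in a finitely generated subgroup $M\subseteq N$ that is normal in a subgroup $G_1\subseteq G$ with property $(*)$.
\end{lem}

\begin{proof}
Choose $u\in T$ with all $uh_i\in T$. For $a=u$ and $b=uh_i$ there is a relation $av=bw$, and hence a nontrivial relation $avbw=bwav$ between words of equal length. This is a relation among the conjugates $u^nh_iu^{-n}$ in which, after cancellation, the highest and the lowest each occur once. So finitely many of these conjugates generate all of them. Let $M$ be generated by the conjugates for all $i$, and let $G_1$ be generated by $u$ and the $uh_i$.
\end{proof}

\begin{lem}\label{hyp}
Let $G$ have property $(*)$ and act isometrically on a tree or a real hyperbolic space, possibly of infinite dimension. Then no two loxodromic elements have disjoint pairs of fixed points. Consequently, $G$ has a subgroup of index at most 2 whose commutator subgroup has no loxodromic element.
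\end{lem}

\begin{proof}
Suppose that there are two such elements. Fix a base point $o$ and a hyperbolicity constant $\delta$. Taking high powers of four loxodromic elements with disjoint pairs of fixed points, we get $h_1,\dots,h_4$ whose Gromov products $(h_io\,|\,h_jo)$ and $(h_i^{-1}o\,|\,h_j^{-1}o)$ are at most $c$ for $i\ne j$, while $d(o,h_io)$ is as large as we like compared with $c+\delta$.

Choose $u$ with all $uh_i\in T$ and $d(o,uo)$ equally large. As before, this is possible because one of $u$ and $uy$ moves $o$ far whenever $y$ does. At most one $i$ has $(u^{-1}o\,|\,h_io)>c+\delta$, and at most one has $(h_i^{-1}o\,|\,uo)>c+\delta$. Let $h$ and $h'$ be two of the remaining $h_i$. Words in $uh$ and $uh'$ trace broken geodesics with long segments and bounded backtracking, which stay uniformly close to geodesics. Two such paths separate as soon as their letters differ. So $uh$ and $uh'$ are a free pair, a contradiction.

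By Gromov's classification of actions, if $G$ has a loxodromic element, then a subgroup of index at most 2 fixes a boundary point. On that subgroup, translation length is the absolute value of the Busemann homomorphism.
\end{proof}

Let $G$ be the group generated by $\rho(S)$. Consider the direct limit of the real N\'eron--Severi spaces of smooth complex models of the finitely generated subfields of $L$ containing $\tau K$. We divide each intersection form by the degree over $\tau K$. The limit has a form with exactly one positive direction, which $G$ preserves up to positive scalars. So $G$ acts on a real hyperbolic space. By Lemma \ref{hyp}, we may take the subgroup $H$ of Proposition \ref{flat} to be normal and such that $N=[H,H]$ has no loxodromic element.

Let $M\subseteq N$ be finitely generated, and let $F\supseteq\tau K$ be an $M$-stable finitely generated subfield of $L$. The kernel of the action of $M$ on $F$ acts on every larger such field through a group of order at most $C_0$, so it is finite. In particular, $M$ acts faithfully on $F$ when $F$ is large enough. By \cite{DF,Cantat} and \cite[Theorem 1.1]{LPU}, a finitely generated group of birational maps of a surface with no loxodromic element is of one of two kinds:
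\begin{itemize}
\item[(B)] it has bounded degree, and hence lies in an algebraic group acting on a smooth projective model; or
\item[(P)] it contains a parabolic element and preserves a unique fibration onto a curve. The fibers have genus at most 1, and their class gives the only fixed point on the boundary.
\end{itemize}
The kind of $M$ does not depend on $F$, since (B) means that the orbits in the hyperbolic space are bounded.

\begin{prop}\label{nofree}
The group $N$ has no nonabelian free subgroup.
\end{prop}

\begin{proof}
Otherwise, by Lemma \ref{milnor}, some finitely generated $M\subseteq N$ contains such a subgroup and is normal in a group $G_1$ with property $(*)$. We extend scalars to $\bC$.

In case (B), let $\fm$ be the Lie algebra of the Zariski closure of $M$. It is a finite-dimensional space of derivations of $F$, and these extend uniquely to $L$. The closures attached to two $M$-stable fields $F\subseteq F'$ are isogenous, so $\fm$ does not depend on $F$. Therefore $G_1$ acts linearly on $\fm$ by conjugation, and its image is virtually nilpotent. The elements of $M$ that act trivially centralize the identity component of the closure, so they form a virtually abelian group. Thus $M$ is virtually solvable, a contradiction.

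In case (P), the fibration is defined over $k$ by uniqueness. Let $L_0$ be the algebraic closure in $L$ of the function field of its base. The group $G_1$ fixes the boundary point fixed by $M$, and fibrations with proportional fiber classes coincide, so $G_1$ preserves $L_0$. This field is a union of $M$-stable function fields of curves. By Proposition \ref{finite}, the image of $M$ in $\Aut(L_0)$ acts faithfully on one of them. The argument of case (B) then shows that this image is virtually solvable, so the kernel contains a nonabelian free group. Using Lemma \ref{milnor} again, we may assume that $M$ fixes $L_0$ pointwise.

The curve over $L_0$ with function field $FL_0$ must now have genus 0. By Tsen's theorem it is $\bP^1$, and $M$ is Zariski dense in $\PGL_2(L_0)$. An $M$-equivariant cover of this curve has a finite $M$-stable branch locus, which must be empty. Thus $L=L_0(y)$, and
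\[ G_1\subseteq\PGL_2(L_0)\rtimes\Aut(L_0). \]

Let $R$ be the $\bC$-algebra generated by the adjoint traces of the elements of $M$. It is $G_1$-stable, and it is finitely generated because $M$ is. Its fraction field $k'$ is $\bC$ or the function field of a curve. By Vinberg's theorem \cite{Vinberg}, $M$ lies in the $k'$-points of a $k'$-form of $\PGL_2$, and this form is split by Tsen's theorem. After conjugating, $M\subseteq\PGL_2(k')$. If $(A,\sigma)\in G_1$, then $A$ conjugates the Zariski dense group $\sigma(M)\subseteq\PGL_2(k')$ to $M$, so $A\in\PGL_2(k')$.

If $k'=\bC$, we obtain a linear quotient of $G_1$ containing $M$, which is impossible. Otherwise, $G_1$ permutes the nonempty finite set of places of $k'$ at which some element of $R$ has a pole. The stabilizer of one place contains $M$, has property $(*)$, and acts on the Bruhat--Tits tree. Some element of $M$ has nonintegral trace, so it is loxodromic. By Zariski density, one of its conjugates has a disjoint pair of fixed points. This contradicts Lemma \ref{hyp}.
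\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Condition (ii) gives polynomially bounded growth, so it excludes (i). If (i) fails, then by Proposition \ref{embed} it suffices to show that $G$ is virtually nilpotent.

By (B), (P), and Lemma \ref{class}, each finitely generated subgroup of $N$ either acts faithfully on a surface as in Lemma \ref{class}(a) or preserves a fibration with fibers of genus at most 1. The base of such a fibration is dominated by $X$, so it has bounded genus. The subgroup therefore has a normal series of bounded length whose factors are abelian or linear of bounded dimension in characteristic 0.

The group $N$ embeds in an ultraproduct of its finitely generated subgroups, so it has such a series too. By Proposition \ref{nofree} and Tits's theorem \cite{Tits}, which needs no finite generation in characteristic 0, each factor is virtually solvable. Hence $N$ and $G$ are virtually solvable.

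By a theorem of Groves (see \cite[Section 4]{Breuillard}), a finitely generated virtually solvable group that is not virtually nilpotent has a subgroup of finite index with a quotient that lies in the affine group of a field and is not virtually nilpotent. For $G$, such a quotient would be a linear group with property $(*)$. So $G$ is virtually nilpotent.
\end{proof}

\section{Preperiodic points}\label{points}

We now assume that $S$ consists of finite morphisms of $X$. Let $G$, $H$, and $N=[H,H]$ be as above. By Theorem \ref{main} we may take $H$ nilpotent, so that $N$ is finitely generated.

\begin{lem}\label{model}
There are normal surfaces $X_1,X_2,X_3$ on which $S$ acts by finite morphisms, and finite surjective equivariant morphisms
\[ X\longleftarrow X_1\lra X_2\longleftarrow X_3, \]
such that the action on $X_3$ extends to the subsemigroup of $G$ generated by $\rho(S)$ and $N$.
\end{lem}

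\begin{proof}
For a finite extension $F$ of $\tau K$, let $X_F$ be the normalization of $X$ in $F$ with respect to $\tau:K\lra F$. Since $S$ consists of finite morphisms, $X_F$ is also the normalization with respect to any element of $\tau S$.

Suppose that $F\subseteq L$ and that $g\in G$ satisfies $gF\subseteq F$. By \eqref{ore}, we may write $g=\rho(a)\rho(b)^{-1}$ with $a,b\in\tau S$. Then $g\circ b\tau=a\tau$, so $g$ induces a finite endomorphism of $X_F$.

Let $F_2$ be the compositum of the fields $s\tau K$ for $s\in S\cup\{1\}$. It lies in $K\cap L$, and $s$ and $\rho(s)$ agree on it. Let $F_3$ be the compositum of its images under $N$. It is finitely generated by Proposition \ref{flat}, and it is stable under $\rho(S)$ because $N$ is normal in $G$. We take $X_1=X_K$, $X_2=X_{F_2}$, and $X_3=X_{F_3}$.
\end{proof}

The remaining argument adapts the induction along the center used for nilpotent groups of automorphisms in \cite{BT}. We return to composing maps rather than embeddings.

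\begin{proof}[Proof of Theorem \ref{prep}]
A preperiodic point lies in $\Prep^{**}(f)$ exactly when it lies on no curve whose points have $f$-orbits of bounded size. This property lifts along finite equivariant morphisms. By the going-down theorem, it also descends when the target is normal. So by Lemma \ref{model} we may assume that $X=X_3$. Replacing $f$ by an iterate, we may assume that $f\in H$. Let $f^{m+n}(x)=f^m(x)$ with $n\ge1$.

Let $J$ be maximal among the subgroups of $N$ that are normal in $H$ and fix $x$. The fixed locus of $J$ is stable under every element of $H$ that acts on $X$. Put
\[ Z=\{y\in X\mid Jy=\{y\}\text{ and }f^{m+n}(y)=f^m(y)\}. \]
Suppose that $g\in H$ acts on $X$ and commutes with $f$ modulo $J$. If $J$ fixes $g(y)$, then $gf^i(y)=f^ig(y)$ for all $i$. Thus $g(x)\in Z$, and the points of $g^{-1}(Z)$ have $f$-orbits of bounded size. If $g(x)$ lay on a curve in $Z$, then going-down would give a curve in $g^{-1}(Z)$ through $x$. Hence $g(x)$ is one of the finitely many isolated points of $Z$.

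If $N/J$ were infinite, it would contain an element of infinite order that is central in $H/J$, since $H$ is finitely generated and nilpotent. Let $g\in N$ represent it. By the previous paragraph, $x$ has a finite orbit under the automorphism $g$, so a power of $g$ fixes $x$. This contradicts the maximality of $J$.

So $H/J$ has finite commutator subgroup, and the preimage $H_0$ of its center has finite index in $G$. The elements of $S$ that map into $H_0$ send $x$ into a finite set. There are finitely many $s_i\in S$ such that, for every $s\in S$, some $s_i\circ s$ maps into $H_0$. Each $s_i$ has finite fibers, so $Sx$ is finite.
\end{proof}

The next example shows that irreducibility is needed, both in Theorem \ref{prep} and in Question \ref{BTQ}.

\begin{example}
Let $X=\bA^2\times\{0,1\}$, and let $e\in\bA^2$ be nonzero. Define
\[ f(z,0)=(2z,0),\quad f(z,1)=(z,1),\quad g(z,0)=(z,1),\quad g(z,1)=(z+e,1). \]
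Then $f\circ g=g$, so every word in $f$ and $g$ has the form $g^m\circ f^n$, and there is no free pair. The origin of the first plane lies in $\Prep^{**}(f)$ but has an infinite orbit under $g$.
\end{example}

We close with the question that remains.

\begin{quest}
Does Theorem \ref{main} hold for irreducible varieties of every dimension?
\end{quest}

Sections \ref{cancel} and \ref{fields} use the dimension only through Theorem \ref{width} and Proposition \ref{finite}. To extend our proof, one would need these two statements in higher dimension, together with a substitute for the surface theory used in Section \ref{nil}.

\end{document}
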